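# Stable blow-up and continuation for the Born–Infeld equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct open sets of smooth finite-energy data for which the Born–Infeld equations of electrodynamics on $\mathbb R^{1+3}$ blow up in finite time. The data are arbitrary small perturbations of two wide colliding beams, and the threshold for blow-up is that the product of the two amplitudes exceeds one. We determine the blow-up rate and, on an open set, the cusp profile. The solution stays smooth in coordinates carried by the energy flow, and it has a unique smooth continuation past the singular time. For beams of Gevrey index below $2$ we follow it through the whole collision, after which the field is classical again.

## 1. Introduction

Born–Infeld electrodynamics [7] is a nonlinear modification of Maxwell's theory in which a point charge has finite energy. Without charges, and with Born's constant equal to one, the equations on $\mathbb R^3$ are

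$$
\begin{cases}
\partial_tB+\nabla\times(B\times v+D/h)=0,\\
\partial_tD+\nabla\times(D\times v-B/h)=0,\\
\nabla\cdot B=\nabla\cdot D=0,
\end{cases}
\qquad
\begin{aligned}
h&=\sqrt{1+|B|^2+|D|^2+|D\times B|^2},\\
v&=D\times B/h .
\end{aligned}
\tag{1.1}
$$

Here $h-1$ is the energy density. Following Brenier [8] and Brenier–Yong [9], set $\tau=1/h$, $b=\tau B$, $d=\tau D$. Then $U=(\tau,v,b,d)$ solves the symmetric system

$$
\begin{cases}
(\partial_t+v\cdot\nabla)\tau=\tau\nabla\cdot v,\\
(\partial_t+v\cdot\nabla)v=b\cdot\nabla b+d\cdot\nabla d+\tau\nabla\tau,\\
(\partial_t+v\cdot\nabla)b=b\cdot\nabla v-\tau\nabla\times d,\\
(\partial_t+v\cdot\nabla)d=d\cdot\nabla v+\tau\nabla\times b,
\end{cases}
\tag{1.2}
$$

together with

$$
|U|^2=1,\qquad \tau v=d\times b,\qquad \nabla\cdot(b/\tau)=\nabla\cdot(d/\tau)=0. \tag{1.3}
$$

Conversely, a solution of (1.2)–(1.3) with $\tau>0$ gives a solution of (1.1).

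Small localized data have global solutions; see Chae–Huh [10] and Speck [23]. Anjolras [2] extended this to perturbations of arbitrary constant fields. Large data are much less understood. All characteristic fields of (1.1) are linearly degenerate [5], so the steepening mechanism behind the theory of stable shock formation [11, 18] is absent.

Singularities do occur for plane waves, which can be integrated explicitly; see Barbashov–Chernikov [3], Brenier [8] and Neves–Serre [19]. By finite speed of propagation, a truncated plane wave also breaks down. This argument does not locate the first singularity, and it does not show that breakdown survives a perturbation.

For related models, the singularity has been described in one space dimension by Kong–Wei–Zhang [15] for the Chaplygin gas and by Nguyen–Tian [20] for strings. For membranes, Eggers, Hoppe and their coauthors [12, 13] found swallowtails by self-similar analysis; see also the simulations in [4]. To our knowledge, neither stable blow-up without symmetry nor a continuation past the singularity has been established for (1.1). This paper proves both.

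We use the flow $X(t,a)=a+\xi(t,a)$ of $v$. Put $F=\nabla_aX$, $m=\tau|_{t=0}$, $\beta=F^{-1}b$ and $\gamma=F^{-1}d$. By Piola's identities, (1.2) becomes a polynomial system for $Z=(\xi,v,\beta,\gamma,m)$ in the variables $(t,a)$:

$$
\begin{cases}
\partial_t\xi=v,\qquad \partial_tm=0,\\
\partial_tv=\beta\cdot\nabla b+\gamma\cdot\nabla d+G\nabla\tau,\\
\partial_t\beta=-m\,\nabla\times(F^Td),\qquad \partial_t\gamma=m\,\nabla\times(F^Tb),
\end{cases}
\tag{1.4}
$$

where

$$
F=I+\nabla\xi,\quad G=m\operatorname{cof}F,\quad \tau=m\det F,\quad b=F\beta,\quad d=F\gamma .
$$

Data $(B_0,D_0)$ correspond to the state $Z_0=(0,v_0,b_0,d_0,\tau_0)$, and the vacuum is $Z_\infty=(0,0,0,0,1)$. System (1.4) still makes sense where $\tau=0$, that is, where $h$ is infinite. There it is only weakly hyperbolic, and the usual energy estimate loses derivatives. Its largest characteristic speed is

$$
c(\zeta)=\big(|G\zeta|^2+(\beta\cdot\zeta)^2+(\gamma\cdot\zeta)^2\big)^{1/2}.
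$$

**Definition 1.1.** Let $H^\infty=\bigcap_kH^k(\mathbb R^3)$. A solution of (1.1) is *classical* if $(B,D)$ is a smooth function of $t$ with values in $H^\infty$. A state or solution of (1.4) is *smooth* if the same is true of $Z-Z_\infty$. Its *fold* is the set $\{\tau=0\}$. It is *admissible* if it is smooth and its fold is spacelike, in the sense that

$$
\partial_t\tau+c(\nabla\tau)<0\quad\text{wherever }\tau=0 .
$$

For a single state, $\partial_t\tau$ stands for $(G\nabla)\cdot v$.

To describe the data, write $x=(x_1,x')$. Let $\varphi,\psi\in C_c^\infty(\mathbb R_{x_1}\times\mathbb R^2_y;e_1^\perp)$ have zero mean in $x_1$ and be supported in $\{x_1<0\}$ and $\{x_1>0\}$ respectively. With $\mathcal D=\varphi+\psi$ and $\mathcal B=e_1\times(\varphi-\psi)$, set

$$
D_0^\varepsilon(x)=\Big(\mathcal D-\varepsilon e_1\!\int_{-\infty}^{x_1}\!\operatorname{div}_y\mathcal D\Big)(x_1,\varepsilon x'),\qquad
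B_0^\varepsilon(x)=\Big(\mathcal B-\varepsilon e_1\!\int_{-\infty}^{x_1}\!\operatorname{div}_y\mathcal B\Big)(x_1,\varepsilon x').
\tag{1.5}
$$

These fields are divergence free and compactly supported. They represent two beams of width $1/\varepsilon$ and arbitrary polarization, moving toward each other. Let

$$
\Pi(x_1,\tilde x_1,y)=|\varphi(x_1,y)|^2\,|\psi(\tilde x_1,y)|^2 .
$$

Our main result is the following.

**Theorem 1.2.**

(a) *If $\max\Pi<1$, the lifespan of the classical solution with data (1.5) tends to infinity as $\varepsilon\to0$.*

(b) *Suppose that $\max\Pi>1$ and that $1$ is a regular value of $\Pi$. For every small $\varepsilon>0$ there are an integer $N$ and an $H^N$ neighbourhood of $(B_0^\varepsilon,D_0^\varepsilon)$ in which all divergence-free $H^\infty$ data have the following properties.*

1. *The lifespan $T_*$ is finite, and as $t\uparrow T_*$,*
$$\|h(t)\|_{L^\infty}\simeq\|(B,D)(t)\|_{L^\infty}\simeq (T_*-t)^{-1}.$$
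2. *System (1.4) has a unique smooth solution on $[0,T]$ for some $T>T_*$, and this solution is admissible. For $t>T_*$ the map $X(t,\cdot)$ is not injective. On every sheet where $\tau\ne0$, the field $(b/\tau,\,d/|\tau|)\circ X^{-1}$ solves (1.1).*

(c) *There are $\varphi,\psi$ for which the conclusions of* (b) *hold and, throughout the neighbourhood, $h$ blows up at exactly one point $x_*$ at time $T_*$. Near $(T_*,x_*)$ there is a smooth function $\zeta$ such that, for $t<T_*$,*

$$
h(t,x)\simeq\Big(T_*-t+|x'-x_*'|^2+|x_1-\zeta(t,x')|^{2/3}\Big)^{-1}.
\tag{1.6}
$$

By Sard's theorem, the regular value condition holds for $(A\varphi,\psi)$ for almost every $A>0$. Theorem 1.2 rests on a general result that involves neither beams nor the constraints (1.3).

**Theorem 1.3.**

(i) *Every admissible state launches an admissible solution of (1.4) on some time interval. An admissible solution is the only smooth solution with its initial value.*

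(ii) *Let $\bar Z$ be an admissible solution on $[0,T]$ and let $k\ge0$. There are $N$ and $C$ such that every smooth state $Z_0$ close enough to $\bar Z(0)$ in $H^N$ launches an admissible solution on $[0,T]$, and*
$$\sup_{[0,T]}\|Z-\bar Z\|_{H^k}\le C\|Z_0-\bar Z(0)\|_{H^N}.$$

(iii) *Let $Z$ be a smooth solution on $[0,T)$, $T<\infty$. Suppose that for some $M\ge1\ge\theta>0$ and all $t<T$,*

$$
\|(F,v,\beta,\gamma,m)\|_{W^{3,\infty}}\le M,\qquad \partial_t\tau+c(\nabla\tau)\le-\theta\ \text{ wherever }|\tau|<\theta .
\tag{1.7}
$$

*Then $Z$ extends to an admissible solution beyond $T$.*

The case $\beta=\gamma=0$ is the Chaplygin gas with arbitrary vorticity.

Later in the collision the fold may cease to be spacelike. For Gevrey beams we can continue regardless. We call a solution *Gevrey of index $\sigma$* if $e^{\rho\langle\partial\rangle^{1/\sigma}}(Z-Z_\infty)$ is bounded in $L^2$ on its time interval for some $\rho>0$.

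**Theorem 1.4.** *Let $\varphi,\psi$ be of Gevrey index $\sigma\in(1,2)$, with no condition on $\Pi$. There is $T_1$ such that, for every $T>T_1$ and all small $\varepsilon$, the data (1.5) launch a unique Gevrey solution of (1.4) of index $\sigma$ on $[0,T]$. Each of its sheets solves (1.1). For $T_1\le t\le T$ there is only one sheet, and it is a classical solution of (1.1).*

We do not claim that every singularity of (1.1) is of the type described here. Nor do we treat $C^\infty$ data across folds that are not spacelike.

Several of our tools are known. The lost derivative is cancelled by a regularized form of Alinhac's good unknown [1]. Weights adapted to a spacelike degeneracy come from the theory of effectively hyperbolic operators, due to Oleinik [22], Ivrii–Petkov [14] and Nishitani [21]. In Section 4 we share the loss among the unknowns by measuring them at different Sobolev orders. This goes back to Leray–Ohya [16], and Li–Yang [17] use it with magnetic directional derivatives as additional unknowns.

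Section 2 proves Theorem 1.3, Section 3 proves Theorem 1.2, and Section 4 proves Theorem 1.4.

## 2. Well-posedness across the fold

We introduce two parameters $\varepsilon,\nu\in[0,1]$. From now on $\nabla=(\partial_1,\varepsilon\partial_2,\varepsilon\partial_3)$, with components $\nabla_k$, while $\partial$ and $\Delta$ are the ordinary gradient and Laplacian. We write $(1.4)_{\varepsilon,\nu}$ for system (1.4) with this $\nabla$ and with $\nu\Delta Z$ added on the right. If $Z(t,a_1,y)$ solves $(1.4)_{\varepsilon,0}$ with $\varepsilon>0$, then $Z(t,a_1,\varepsilon a')$ solves the original system. The viscosity $\nu$ serves only to construct solutions.

**Notations.** The norm and inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Repeated indices are summed. The inhomogeneous Littlewood–Paley blocks are $\Delta_\lambda$, $\lambda\in\{1,2,4,\dots\}$.

### 2.1. A priori estimate

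Let $Y=(F,v,\beta,\gamma,m)$, so that $U=U(Y)$ is a polynomial. For $n\in\mathbb R^3$ and $p,q\in\mathbb R$, define a symmetric matrix by

$$
\mathsf A(n,p,q)(\dot\tau,\dot v,\dot b,\dot d)=\big(n\cdot\dot v,\ \ \dot\tau n+p\dot b+q\dot d,\ \ p\dot v-n\times\dot d,\ \ q\dot v+n\times\dot b\big).
$$

Its norm is $\mathsf c=(|n|^2+p^2+q^2)^{1/2}$. Indeed, on $\dot\tau$ and the components parallel to $n$, its eigenvalues are $0,\pm\mathsf c$. On the perpendicular components, $n\times$ has eigenvalues $\pm i|n|$, and we get two Hermitian $3\times3$ blocks with characteristic polynomial $x^3-\mathsf c^2x$.

Set $\mathcal A^k(Y)=\mathsf A(Ge_k,\beta_k,\gamma_k)$ and $A^j(U)=\mathsf A(\tau e_j,b_j,d_j)$. Since $GF^T=F^TG=\tau I$, we have

$$
F_{jk}\,\mathcal A^k(Y)=A^j(U(Y)),\qquad |\zeta_k\mathcal A^k|=c(\zeta).
\tag{2.1}
$$

We have $\partial_tF=\nabla v+\nu\Delta F$ and $\nabla\times(F^Td)=\nabla d_i\times F^Te_i$. Hence

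$$
\partial_tY=\mathcal N(Y,\nabla U)+\nu\Delta Y,
\tag{2.2}
$$

where $\mathcal N$ is a polynomial that is linear in its second argument. The identity $F(n\times F^Te_i)=((\operatorname{cof}F)n)\times e_i$ gives

$$
U'(Y)\,\mathcal N(Y,\Xi)=\mathcal A^k(Y)\,\Xi_k\qquad\text{for all }Y,\ \Xi .
\tag{2.3}
$$

Therefore

$$
\partial_tU=\mathcal A^k\nabla_kU+\nu\Delta U+\nu Q(Y,\partial Y),\qquad Q=-U''(Y)[\partial_kY,\partial_kY].
\tag{2.4}
$$

**Assumption 2.1.** $Z$ is a smooth solution of $(1.4)_{\varepsilon,\nu}$ on $[0,T]$ and satisfies (1.7). The function $\bar Z$ is smooth and solves the same system up to an error $f$.

**Theorem 2.2.** *There is an integer $K=K(M,\theta)$ such that, under Assumption 2.1 and for every $s\ge2K+6$,*

$$
\sup_{[0,T]}\|Z-\bar Z\|_{H^{s-K-1}}\le C_*\Big(\|(Z-\bar Z)(0)\|_{H^{s+1}}+\sup_{[0,T]}\|f\|_{H^{s+1}}\Big).
$$

*The constant $C_*$ depends only on $s,M,\theta,T$ and finitely many Sobolev norms of $\bar Z-Z_\infty$. In particular it is independent of $\varepsilon$ and $\nu$.*

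Until the end of this proof, $C$ depends **only on $M$**, and $C_*$ is as in the theorem. The distinction matters because $s$ is chosen after $K$.

We now define the energy. For each $\lambda$, let

$$
r=(\tau^2+\lambda^{-1})^{1/2},\qquad \omega=(r+\tau)^K,\qquad \Gamma_j=\frac{\tau}{r^2}\,G_{jk}\nabla_kU .
$$

The vector $\Gamma_j$ is a regularization of the Eulerian derivative $\partial_{x_j}U$. By (1.7) and (2.2), the functions $Y$, $\partial Y$ and $\partial_tY$ are bounded by $C$ in $W^{1,\infty}$. Hence

$$
\lambda^{-1/2}\le r\le C,\qquad r|\Gamma|+r^2|\partial_{t,a}\Gamma|\le C,\qquad \partial_{t,a}\omega=K\omega\,\frac{\partial_{t,a}\tau}{r}.
\tag{2.5}
$$

From $F^TG=\tau I$ we also obtain

$$
\nabla_kU=F_{jk}\Gamma_j+\frac{1}{\lambda r^2}\nabla_kU .
\tag{2.6}
$$

Where $|\tau|\ge\theta$ we have $r\ge\theta$. Thus (1.7) implies, at every point,

$$
\frac{\partial_t\tau+c(\nabla\tau)}{r}\le-\frac\theta r+\frac C\theta .
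\tag{2.7}
$$

**Definition 2.3.** Put $w_\lambda=(U_\lambda,\xi_\lambda,Y_\lambda)=\Delta_\lambda(U-\bar U,\ \xi-\bar\xi,\ Y-\bar Y)$, and let $v_\lambda$ and $F_\lambda$ denote the corresponding components. With a constant $L\ge1$, set

$$
V=U_\lambda-\xi_\lambda^j\Gamma_j,\qquad W=\Big(V,\ \frac{L\xi_\lambda}{r},\ \frac{LY_\lambda}{\lambda r}\Big),
$$

$$
e_\lambda=\|\omega W\|^2,\qquad \mathfrak d_\lambda=\|r^{-1/2}\omega W\|^2,\qquad E^2=\sum_\lambda\lambda^{2s}e_\lambda .
$$

We take $L\ge 2\sup r|\Gamma|$. Then, with absolute constants,

$$
|W|\simeq|U_\lambda|+\frac{L|\xi_\lambda|}{r}+\frac{L|Y_\lambda|}{\lambda r}.
\tag{2.8}
$$

**Remark 2.4.** Where $|\tau|\gg\lambda^{-1/2}$, $V$ is Alinhac's unknown. It removes the loss of derivative at the price of coefficients of size $1/|\tau|$. Where $|\tau|\lesssim\lambda^{-1/2}$, the weights in $W$ reduce the loss to a growth rate $\lambda^{1/2}$. In both regions the growth rate is $C/r$, which the weight $\omega$ absorbs by (2.7).

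### 2.2. Weights and paralinearization

Since $r+\tau=\lambda^{-1/2}e^{\operatorname{arsinh}(\sqrt\lambda\,\tau)}$ and $|\operatorname{arsinh}x-\operatorname{arsinh}x'|\le2\log(1+|x-x'|)$, each weight $\varpi_\lambda\in\{\omega,\ r^{-1/2}\omega,\ r^{-1}\omega\}$ satisfies

$$
\varpi_\lambda(a)\le\big(1+C\lambda^{1/2}|a-a'|\big)^{\ell}\varpi_\lambda(a'),\qquad \ell=2K+1 .
\tag{2.9}
$$

Moreover $(r+\tau)(r-\tau)=\lambda^{-1}$, and $r$ decreases with $\lambda$. It follows that

$$
\varpi_\lambda\le\max(\lambda/\mu,\mu/\lambda)^{\ell}\,\varpi_\mu,\qquad C_*^{-1}\lambda^{-K}\le\varpi_\lambda\le C_*\lambda^{1/2}.
\tag{2.10}
$$

For a rapidly decreasing $k$, let $k_\lambda=\lambda^3k(\lambda\,\cdot)$. By (2.9),

$$
\|\varpi_\lambda\,(k_\lambda*g)\|\le\Big(\int|k(z)|\,(1+C\lambda^{-1/2}|z|)^\ell\,dz\Big)\|\varpi_\lambda g\| .
\tag{2.11}
$$

The integral tends to $\|k\|_{L^1}$ as $\lambda\to\infty$. Bernstein's inequalities follow from convolution formulas. So there is $\lambda_0=\lambda_0(M,K)$ such that

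$$
\|\varpi_\lambda\,\partial\Delta_\lambda g\|\simeq\lambda\|\varpi_\lambda\Delta_\lambda g\|\qquad(\lambda\ge\lambda_0)
\tag{2.12}
$$

with **absolute** constants. The upper bound holds for every $\lambda$ with a constant $C_*$.

Write $\|g\|_\alpha^2=\sum_\lambda\lambda^{2\alpha}\|\varpi_\lambda\Delta_\lambda g\|^2$. The next lemma is a weighted form of Bony's paralinearization [6].

**Lemma 2.5.** *Let $\alpha\ge\ell+3$ and let $\mathcal P$ be a polynomial. Let $u,\bar u\in u_\infty+H^\infty$, with $u_\infty$ constant and $\|u\|_{W^{1,\infty}}\le C$. Then*

$$
\Delta_\lambda\big(\mathcal P(u)-\mathcal P(\bar u)\big)=\mathcal P'(u)\Delta_\lambda(u-\bar u)+\varrho_\lambda,\qquad
\sum_\lambda\lambda^{2\alpha+2}\|\varpi_\lambda\varrho_\lambda\|^2\le C_*\|u-\bar u\|_\alpha^2,
$$

*where $C_*$ may depend on finitely many Sobolev norms of $\bar u-u_\infty$.*

*Proof.* Consider first a product $gg'$. Write $g_\mu=\Delta_\mu g$, and let $g_{<\mu}$ be the sum of the blocks below $\mu/8$. By Bony's decomposition, $\Delta_\lambda(gg')-g\,g'_\lambda-g'g_\lambda$ is the sum of

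$$
\sum_{\mu\approx\lambda}\Big([\Delta_\lambda,g_{<\mu}]g'_\mu+(g_{<\mu}-g)\Delta_\lambda g'_\mu\Big),
$$

the same expression with $g$ and $g'$ exchanged, and $\sum_{\mu'\approx\mu\gtrsim\lambda}\Delta_\lambda(g_{\mu'}g'_\mu)$.

Each summand is pointwise bounded by $\mu^{-1}\|g\|_{W^{1,\infty}}\,k_\lambda*|g'_\mu|$, or by the symmetric expression, for a fixed rapidly decreasing $k\geq 0$. By (2.10) and (2.11), its weighted norm multiplied by $\lambda^{\alpha+1}$ is at most

$$
C_*(\lambda/\mu)^{\alpha+1-\ell}\,\|g\|_{W^{1,\infty}}\,\mu^\alpha\|\varpi_\mu g'_\mu\| .
$$

These bounds are summable in $\ell^2$. By induction on the number of factors,

$$
\Big\|\lambda^{\alpha+1}\varpi_\lambda\Big(\Delta_\lambda\prod_ig^i-\sum_i\Delta_\lambda g^i\prod_{j\ne i}g^j\Big)\Big\|_{\ell^2L^2}\le C_*\sum_i\|g^i\|_\alpha\prod_{j\ne i}\|g^j\|_{W^{1,\infty}} .
$$

Now expand $\mathcal P(u)-\mathcal P(\bar u)$ in $u-\bar u$ and $\bar u-u_\infty$. Every monomial contains $u-\bar u$. The terms in which $\Delta_\lambda$ falls on $u-\bar u$ add up to $\mathcal P'(u)\Delta_\lambda(u-\bar u)$. Those in which it falls on $\bar u-u_\infty$ are bounded by $C_*\|u-\bar u\|_{L^\infty}|\Delta_\lambda(\bar u-u_\infty)|$. Finally, $\|u-\bar u\|_{W^{1,\infty}}\le C_*\|u-\bar u\|_\alpha$ by (2.10) and Bernstein's inequality. ∎

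From now on $\mathfrak r_\lambda$ denotes any nonnegative sequence with

$$
\sum_\lambda\lambda^{2s}\mathfrak r_\lambda\le C_*\big(E^2+\|f\|_{H^{s+1}}^2\big).
$$

In particular $C_*e_\lambda$ is such a sequence.

By (2.8), $E$ controls $\|U-\bar U\|_s$ with weight $\omega$, and $\|Y-\bar Y\|_{s-1}$ with weight $\omega$ or $\omega/r$. We apply Lemma 2.5 three times:

- to $U(Y)$, with $\alpha=s-1$ and weight $\omega/r$;
- to $\mathcal A^k\nabla_kU$ and $\mathcal N$, as polynomials in $(Y,\nabla U)$, with $\alpha=s-1$ and weight $\omega$;
- to $Q$, as a polynomial in $(Y,\partial Y)$, with $\alpha=s-2$ and weight $\omega$.

With $\dot{\mathcal A}^k=(\mathcal A^k)'(Y)Y_\lambda$, we obtain

$$
U'(Y)Y_\lambda=U_\lambda+\varrho^0,\qquad \partial_tw_\lambda=(g^U,g^\xi,g^Y)+\nu\Delta w_\lambda+\nu(Q_\lambda,0,0),
\tag{2.13}
$$

where

$$
\begin{aligned}
g^U&=\mathcal A^k\nabla_kU_\lambda+\dot{\mathcal A}^k\nabla_kU+\varrho^1,& g^\xi&=v_\lambda+\varrho^2,\\
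|g^Y|&\le C(|\partial U_\lambda|+|Y_\lambda|)+|\varrho^3|,& |Q_\lambda|&\le C(|Y_\lambda|+|\partial Y_\lambda|)+|\varrho^4| .
\end{aligned}
$$

The remainders include the error $f$. Since $r^{-1}\le\lambda^{1/2}$, they satisfy

$$
\Big\|\omega\Big(\frac{\varrho^0}{r},\ \varrho^1,\ \frac{\varrho^2}{r},\ \frac{\varrho^3}{\lambda r},\ \frac{\varrho^4}{\lambda}\Big)\Big\|^2\le\mathfrak r_\lambda .
\tag{2.14}
$$

Write $\omega W=\mathcal Tw_\lambda$, with a matrix function $\mathcal T$. Then $\frac12\frac{d}{dt}e_\lambda=I_1+I_2+I_3$, where

$$
I_3=\nu\big(\mathcal T(\Delta w_\lambda+(Q_\lambda,0,0)),\ \mathcal Tw_\lambda\big).
$$

The terms $I_1$ and $I_2$ come from $V$ and from the other components of $W$ respectively, with $\partial_tw_\lambda$ replaced by $(g^U,g^\xi,g^Y)$. We make this replacement in the next two subsections.

For $\lambda<\lambda_0$, both $r^{-1}$ and $\lambda$ are bounded by $C_*$, so $|I_1|+|I_2|+|I_3|\le\mathfrak r_\lambda$. We may therefore assume $\lambda\ge\lambda_0$, and we may enlarge $\lambda_0$.

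### 2.3. The good unknown

**Proposition 2.6.** $\ I_1\le C\mathfrak d_\lambda-K\theta\|r^{-1/2}\omega V\|^2+\mathfrak r_\lambda$.

*Proof.* Differentiate the polynomial identity (2.1) in the direction $Y_\lambda$. Since $F_\lambda=\nabla\xi_\lambda$, we get

$$
F_{jk}\dot{\mathcal A}^k=A^j(U_\lambda+\varrho^0)-(\nabla_k\xi^j_\lambda)\,\mathcal A^k .
$$

Let $\mathcal L=\partial_t-\mathcal A^k\nabla_k$. By (2.6),

$$
\mathcal LU_\lambda=A^j(U_\lambda+\varrho^0)\Gamma_j-(\nabla_k\xi_\lambda^j)\mathcal A^k\Gamma_j+\frac{1}{\lambda r^2}\dot{\mathcal A}^k\nabla_kU+\varrho^1 .
$$

On the other hand,

$$
\mathcal L(\xi^j_\lambda\Gamma_j)=(v_\lambda+\varrho^2)^j\,\Gamma_j-(\nabla_k\xi_\lambda^j)\mathcal A^k\Gamma_j+\xi_\lambda^j\,\mathcal L\Gamma_j .
$$

The terms containing $\nabla\xi_\lambda$ cancel when we subtract. By (2.5) and (2.8),

$$
|\mathcal LV|\le\frac Cr|W|+\frac Cr\big(|\varrho^0|+|\varrho^2|\big)+|\varrho^1| .
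$$

The matrices $\mathcal A^k$ are symmetric, so integration by parts gives

$$
I_1=\int\omega^2V\cdot\Big(\mathcal LV-\frac12(\nabla_k\mathcal A^k)V+\frac Kr\big(\partial_t\tau-\mathcal A^k\nabla_k\tau\big)V\Big).
$$

The claim follows from (2.1), (2.7) and (2.14). ∎

### 2.4. The displacement and the coefficients

**Proposition 2.7.** $\ I_2\le CL\mathfrak d_\lambda-K\theta\big(\mathfrak d_\lambda-\|r^{-1/2}\omega V\|^2\big)+\mathfrak r_\lambda$.

*Proof.* Let $W'=(L\xi_\lambda/r,\ LY_\lambda/(\lambda r))$. Since $|\partial_tr|\le C$,

$$
|\partial_tW'|\le\frac Cr|W'|+\frac{CL}r\Big(|U_\lambda|+\frac{|\partial U_\lambda|}{\lambda}\Big)+C|W'|+L\Big(\frac{|\varrho^2|}r+\frac{|\varrho^3|}{\lambda r}\Big).
$$

By (2.12) and (2.8), $\lambda^{-1}\|r^{-1/2}\omega\,\partial U_\lambda\|\le C\mathfrak d_\lambda^{1/2}$. Hence

$$
\int\omega^2W'\cdot\partial_tW'\le CL\mathfrak d_\lambda+\mathfrak r_\lambda .
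$$

The remaining term is $\int Kr^{-1}\partial_t\tau\,\omega^2|W'|^2$, and it is bounded by (2.7). ∎

### 2.5. The viscous terms

**Proposition 2.8.** *If $L$ is large in terms of $M$, then $I_3\le\mathfrak r_\lambda$.*

*Proof.* By (2.5), $|(\partial\mathcal T)w|\le C_*\lambda^{1/2}|\mathcal Tw|$ for every vector $w$. Therefore

$$
(\mathcal T\Delta w_\lambda,\mathcal Tw_\lambda)\le-\|\mathcal T\partial w_\lambda\|^2+C_*\lambda^{1/2}\|\mathcal T\partial w_\lambda\|\,e_\lambda^{1/2}.
$$

The equivalence (2.8) holds for every vector. Together with (2.12), it gives $\|\mathcal T\partial w_\lambda\|\simeq\lambda e_\lambda^{1/2}$ with absolute constants. After enlarging $\lambda_0$, the right side above is at most $-c_0\lambda^2e_\lambda$ for an absolute $c_0>0$.

Next, (2.12) and $r\le C$ give

$$
\|\omega Q_\lambda\|\le CL^{-1}\lambda^2e_\lambda^{1/2}+\|\omega\varrho^4\| .
$$

If $L\ge2C/c_0$, then $I_3\le\nu c_0^{-1}\lambda^{-2}\|\omega\varrho^4\|^2\le\mathfrak r_\lambda$. ∎

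### 2.6. Proofs of Theorems 2.2 and 1.3

*Proof of Theorem 2.2.* Fix $L=L(M)$ as above, and then choose $K$ with $K\theta\ge C+CL$. Propositions 2.6–2.8 give $\frac d{dt}e_\lambda\le\mathfrak r_\lambda$. Hence

$$
\frac d{dt}E^2\le C_*\big(E^2+\|f\|_{H^{s+1}}^2\big).
$$

By (2.8), (2.10) and the usual product estimates,

$$
C_*^{-1}\|Z-\bar Z\|_{H^{s-K-1}}\le E\le C_*\|Z-\bar Z\|_{H^{s+1}} .
$$

Gronwall's lemma completes the proof. ∎

*Proof of Theorem 1.3.* We work with an arbitrary $\varepsilon\in[0,1]$. Since $\tau\to1$ at infinity, an admissible solution on a compact interval satisfies (1.7) for some $M,\theta$. Uniqueness is therefore Theorem 2.2 with $f=0$.

For existence, let $Z_0$ be admissible. There are $M,\theta,\delta$ such that (1.7) holds for solutions of $(1.4)_{\varepsilon,\nu}$ whenever $\nu\le\delta$ and $\|Z(t)-Z_0\|_{H^8}\le\delta$.

For $\nu>0$, (2.2) is a semilinear heat system whose nonlinearity is of first order. It has a smooth solution as long as $Y$ stays bounded in $H^3$ modulo constants. We recover $\xi$ from $\partial_t\xi-\nu\Delta\xi=v$. Then $F=I+\nabla\xi$, because the difference solves the heat equation with zero data.

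Apply Theorem 2.2 with $\bar Z=Z_\infty$. As long as $t\le1$ and $\|Z(t)-Z_0\|_{H^8}\le\delta$, it bounds $Z-Z_\infty$ in every $H^k$, uniformly in $\nu$. The equation then bounds $\partial_tZ$ as well. So this condition persists on an interval independent of $\nu$. By the Arzelà–Ascoli theorem, a subsequence converges locally to an admissible solution as $\nu\to0$. This proves (i).

Under the hypotheses of (iii), Theorem 2.2 with $\bar Z=Z_\infty$ bounds $Z-Z_\infty$ and $\partial_tZ$ in every $H^k$ on $[0,T)$. Thus $Z(T)$ exists and is admissible, and (i) continues the solution.

We prove (ii) in a stronger form, in which $\bar Z$ solves $(1.4)_{\bar\varepsilon,0}$ and $\varepsilon$ is close to $\bar\varepsilon$. Choose $M,\theta,\delta$ so that (1.7) holds whenever $|\varepsilon-\bar\varepsilon|\le\delta$ and $\|Z(t)-\bar Z(t)\|_{H^6}\le\delta$. The function $\bar Z$ solves $(1.4)_{\varepsilon,0}$ with an error $O(|\varepsilon-\bar\varepsilon|)$ in every Sobolev space. As long as the $H^6$ bound holds, Theorem 2.2 with $s$ large gives

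$$
\|Z(t)-\bar Z(t)\|_{H^{\max(k,6)}}\le C_*\big(\|Z_0-\bar Z(0)\|_{H^N}+|\varepsilon-\bar\varepsilon|\big),\qquad N=s+1 .
\tag{2.15}
$$

If the right side is less than $\delta/2$, a continuity argument and (iii) show that $Z$ exists on $[0,T]$ and satisfies (2.15). ∎

## 3. Collision of two beams

In the rest of the paper $\nu=0$.

### 3.1. The constraints

Let $Z$ be a smooth solution with $m>0$, and put

$$
S=\tfrac12(|U|^2-1),\qquad R=F^Tv-\frac{\gamma\times\beta}{m}.
$$

Then $GR=\tau v-d\times b$, $\ \beta\cdot R=b\cdot v$ and $\gamma\cdot R=d\cdot v$. We claim that

$$
\partial_tS=(G\nabla)\cdot(GR)+\beta\cdot\nabla(\beta\cdot R)+\gamma\cdot\nabla(\gamma\cdot R),\qquad \partial_tR=\nabla S .
\tag{3.1}
$$

The first identity is the scalar product of (2.4) with $U$. The second follows from (1.4), from $F^TG=\tau I$, and from

$$
F^T(\beta\cdot\nabla b)=\tfrac12\nabla|b|^2+(\nabla\times F^Tb)\times\beta
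$$

together with the same formula for $(\gamma,d)$.

Consequently $\Theta=(S,\,GR,\,\beta\cdot R,\,\gamma\cdot R)$ satisfies

$$
\partial_t\Theta=\mathcal C^k\nabla_k\Theta+\mathcal KR,\qquad \partial_tR=\nabla S .
\tag{3.2}
$$

Here the $\mathcal C^k$ are symmetric with $|\zeta_k\mathcal C^k|=c(\zeta)$, and $\mathcal C^k,\mathcal K$ are polynomials in $Y,\partial Y$.

**Lemma 3.1.** *Let $Z$ be admissible on $[0,T]$, with $\tau>0$ and $S=R=0$ at $t=0$. Then $S=R=0$ on $[0,T]$.*

*Proof.* Since $\tau R=F^T(GR)$, we have $|\mathcal KR|\le C|\Theta|/|\tau|$. For $n$ large, (3.2) and (1.7) give

$$
\frac d{dt}\int\tau_+^{2n}|\Theta|^2\le\int\tau_+^{2n}|\Theta|^2\Big(\frac{C+2n(\partial_t\tau+c(\nabla\tau))}{\tau}+C\Big)\le C_n\int\tau_+^{2n}|\Theta|^2 .
$$

So $\Theta=0$ on $\{\tau>0\}$.

On the fold $\partial_t\tau<0$, so $\Theta$ vanishes there to infinite order. Hence $\int_{\{\tau<0\}}|\tau|^{-2n}|\Theta|^2$ is a $C^1$ function of $t$, and it vanishes initially. The logarithmic derivative of its weight is $2n\,\partial_{t,a}\tau/|\tau|$, so it obeys the same differential inequality. Thus $\Theta=0$ everywhere, and $R=0$ by (3.2). ∎

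Take $\varepsilon=1$, and let $Z$ come from divergence-free data $(B_0,D_0)$. Then $S=R=0$ initially. The fields $\beta/m$ and $\gamma/m$ are divergence free for all time, by (1.4).

Suppose $S=R=0$, and consider an open set where $\tau\ne0$ and $(t,a)\mapsto(t,X)$ is injective. There $G\nabla=\tau\nabla_x$, $\ \beta\cdot\nabla=b\cdot\nabla_x$ and $\gamma\cdot\nabla=d\cdot\nabla_x$. So (2.4) is (1.2), and Piola's identity gives the divergence conditions in (1.3). The system (1.2)–(1.3) is invariant under $(\tau,b)\mapsto(-\tau,-b)$. Hence $(b/\tau,\,d/|\tau|)$ solves (1.1) on each such sheet.

If $\tau(t,\cdot)>0$ everywhere, then $X(t,\cdot)$ is a proper local diffeomorphism of $\mathbb R^3$, and hence a global one. By uniqueness for (1.2), we recover the classical solution up to the first time at which $\tau$ vanishes. That time is the lifespan, since $h=1/\tau$.

### 3.2. The limit of infinite width

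Let $Z_0^\varepsilon$ be the state given by (1.5), written in the variables $(a_1,y)=(a_1,\varepsilon a')$. It is smooth in $\varepsilon\in[0,1]$ and equals $Z_\infty$ outside a fixed compact set. For $\varepsilon=0$,

$$
\frac1m=1+|\varphi|^2+|\psi|^2,\qquad v=m\,(|\varphi|^2-|\psi|^2)\,e_1 .
$$

Introduce the mass coordinate $z=\int_0^{a_1}m^{-1}\,da_1$. Let $\bar U$ solve the linear system

$$
\partial_t\tau=\partial_zv_1,\quad \partial_tv=e_1\partial_z\tau,\quad \partial_tb=-e_1\times\partial_zd,\quad \partial_td=e_1\times\partial_zb
\tag{3.3}
$$

with these initial values. Then $\bar b$ and $\bar d$ stay perpendicular to $e_1$. When $\varepsilon=0$, we have $F=I+\partial_1\xi\otimes e_1$ and $G\nabla=e_1\partial_z$. It follows that

$$
\bar Z=\Big(\int_0^t\bar v,\ \bar v,\ \bar b,\ \bar d,\ m\Big)
$$

is a global smooth solution of $(1.4)_{0,0}$, with $U(\bar Y)=\bar U$.

Express $|\varphi|^2$ and $|\psi|^2$ as functions of $(z,y)$. Let $\Phi$ and $\Psi$ be their values at $(z-t,y)$ and $(z+t,y)$ respectively. D'Alembert's formula for $\tau\pm v_1$ gives

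$$
\bar\tau=\frac{1-\Phi\Psi}{(1+\Phi)(1+\Psi)},\qquad \bar v=\frac{\Phi-\Psi}{(1+\Phi)(1+\Psi)}\,e_1 .
\tag{3.4}
$$

In particular $\sup|\bar v|<1$.

Send $(t,a_1,y)$ to $(x_1,\tilde x_1,y)$, where $x_1$ and $\tilde x_1$ have mass coordinates $z-t$ and $z+t$. This is a diffeomorphism of $\mathbb R^4$ that transforms $\Phi\Psi$ into $\Pi$. By the position of the supports, $\Phi\Psi=0$ for $t\le0$.

### 3.3. Blow-up and continuation

*Proof of Theorem 1.2* (a). If $\max\Pi<1$, then $\inf\bar\tau>0$. Given $T$, estimate (2.15) with $\bar\varepsilon=0$ provides, for small $\varepsilon$, a solution on $[0,T]$ with $\tau>0$. By Section 3.1 it is classical. ∎

*Proof of Theorem 1.2* (b). Since $\max\Pi>1$, the function $\bar\tau$ vanishes for the first time at some $\bar t>0$. Each zero of $\bar\tau(\bar t,\cdot)$ is a minimum, so the spatial gradient vanishes there. Since $1$ is a regular value of $\Pi$, the spacetime gradient does not. Thus

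$$
\partial_t\bar\tau<0\quad\text{at every zero of }\bar\tau(\bar t,\cdot).
\tag{3.5}
$$

This is the only use of the regular value condition. By compactness, $\bar Z$ is admissible on $[0,T]$ for some $T>\bar t$, and $\min\bar\tau(T,\cdot)<0$.

By (2.15), for small $\varepsilon$ the state $Z_0^\varepsilon$ launches an admissible solution on $[0,T]$ with $\min\tau(T,\cdot)<0$ and $\sup|v|<1$. Fix such an $\varepsilon$ and return to the original variables. The map $(B_0,D_0)\mapsto Z_0$ is continuous in $H^N$. By Theorem 1.3(ii), the same three properties therefore hold for all data in an $H^N$ neighbourhood.

For such data, let $T_*<T$ be the first time at which $\tau$ vanishes, say at $a_*$. By Section 3.1, $T_*$ is the lifespan and every sheet solves (1.1). Uniqueness is Theorem 1.3(i).

Clearly $\tau(t,a_*)\le C(T_*-t)$. Conversely, suppose $\tau(t,a)<\theta\min(1,T_*-t)$ for some $t<T_*$. Then (1.7) forces $\tau(\cdot,a)$ to vanish before $T_*$, which is impossible. Hence $\|h(t)\|_{L^\infty}\simeq(T_*-t)^{-1}$. Where $\tau$ is small, $|b|^2+|d|^2=1-\tau^2-|v|^2$ is bounded below, so $|(B,D)|\simeq h$ there.

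Finally, $\partial_t\tau<0$ at every zero of $\tau$, so $\tau(t,a_*)<0$ for $t>T_*$. Thus $\det F$ takes both signs, and $X(t,\cdot)$ is not injective. ∎

### 3.4. The profile

*Proof of Theorem 1.2* (c). We prescribe the beams in the mass coordinate. Let $\chi(z,y)\in C_c^\infty$ be supported in $\{-3<z<-1\}$, with $0\le\chi\le1$ and $\chi=1$ near $(-2,0)$. Put

$$
g(z,y)=\chi(z,y)\exp\Big(-\tfrac12\big[(z+2)+(z+2)^2+|y|^2\big]\Big),
$$

$$
\varphi=\big(g(z,y)-g(z+4,y)\big)e_2,\qquad \psi(z,y)=\varphi(-z,y).
$$

Define $x_1=\int_0^z(1+|\varphi|^2+|\psi|^2)^{-1}dz$. The two bumps in each beam cancel in the $x_1$-mean. For $t\le3$ only the two leading bumps overlap, and

$$
\Phi\Psi\le\exp\big(2(t-2)-2(t-2)^2-2z^2-2|y|^2\big),
$$

with equality near $(t,z,y)=(2,0,0)$. So $\bar t=2$, and $\bar\tau(2,\cdot)$ has a single zero. At this zero (3.5) holds and the Hessian is positive definite. The proof of (b) therefore applies.

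These properties persist under $C^3$-small perturbations. Hence, for small $\varepsilon$ and all nearby data, $\tau(T_*,\cdot)$ has a single zero $a_*$, which is nondegenerate. Let $x_*=X(T_*,a_*)$. Then $h$ stays bounded away from $x_*$.

Write $X=(X_1,X')$. The matrix $\partial_{a'}X'$ is close to the identity. So we may use $(t,a_1,x')$ as local coordinates, with $x'=X'$, and write $X_1=\Xi(t,a_1,x')$. Put

$$
\delta=a_1-a_{*,1},\qquad \eta=T_*-t+|x'-x_*'|^2 .
$$

By Taylor's formula, near the singular point and for $t\le T_*$,

$$
\partial_{a_1}\Xi=\frac{\det F}{\det\partial_{a'}X'}\simeq\tau\simeq\eta+\delta^2 .
$$

Let $\zeta(t,x')=\Xi(t,a_{*,1},x')$. Integration in $a_1$ gives $|x_1-\zeta|\simeq|\delta|(\eta+\delta^2)$. Consequently

$$
\eta+|x_1-\zeta|^{2/3}\simeq\eta+\delta^2\simeq\tau .
$$

The coordinate patch covers a fixed neighbourhood of $x_*$ for $t$ near $T_*$, and $X(t,\cdot)$ is bijective for $t<T_*$. This proves (1.6). ∎

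## 4. Continuation in Gevrey classes

Let $\kappa=1/\sigma\in(\frac12,1)$. For $0<\rho\le1$, put $|g|_\alpha=\|e^{\rho\langle\partial\rangle^\kappa}\langle\partial\rangle^\alpha g\|$, with inner product $(\cdot,\cdot)_\alpha$. If $g$ has a constant value at infinity, we subtract this constant and add its modulus to the norm.

Since $\langle\cdot\rangle^\kappa$ is subadditive, for $\alpha\ge\alpha'>3/2$ we have, uniformly in $\rho$,

$$
|gg'|_\alpha\le C\big(|g|_\alpha|g'|_{\alpha'}+|g|_{\alpha'}|g'|_\alpha\big).
\tag{4.1}
$$

**Lemma 4.1.** *For a symmetric matrix function $\mathcal A$, uniformly in $\rho$,*

$$
|(\mathcal A\,\partial_kg,g)_4|\le C|\mathcal A|_{7/2}\big(\rho|g|_{4+\kappa/2}^2+|g|_4^2\big)+C|\mathcal A|_{15/4}\,|g|_4\,|g|_{17/4}.
$$

*Proof.* Let $\mathfrak m(\zeta)=e^{\rho\langle\zeta\rangle^\kappa}\langle\zeta\rangle^4$. By symmetry, only the commutator of $\mathcal A$ with this multiplier needs attention. We have

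$$
\frac{|\mathfrak m(\zeta)-\mathfrak m(\eta)|\,|\eta|}{e^{\rho\langle\zeta-\eta\rangle^\kappa}e^{\rho\langle\eta\rangle^\kappa}}
\le C\langle\zeta-\eta\rangle\langle\eta\rangle^4\big(1+\rho\langle\zeta\rangle^{\kappa/2}\langle\eta\rangle^{\kappa/2}\big)+C\langle\zeta\rangle^{1/4}\langle\zeta-\eta\rangle^{15/4}\langle\eta\rangle .
$$

If $|\zeta-\eta|\le\langle\eta\rangle/2$, this is the mean value theorem. Otherwise it follows from $\langle\zeta\rangle+\langle\eta\rangle\le C\langle\zeta-\eta\rangle$. Young's inequality gives the result. ∎

*Proof of Theorem 1.4.* Gevrey classes are stable under composition and under inversion of diffeomorphisms. So for each $T$ there is $\rho_0\in(0,1]$ with the following properties. On $[0,T]$, the solution $\bar Z$ of Section 3.2 is bounded in all the norms $|\cdot|_\alpha$ of radius $\rho_0$. In these norms, both $Z_0^\varepsilon-\bar Z(0)$ and the error of $\bar Z$ in $(1.4)_{\varepsilon,0}$ are $O(\varepsilon)$. We compute $\bar Y$ and $\bar U$ from $\bar Z$ using the present value of $\varepsilon$.

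Treat $U$ and $Y$ as independent unknowns in

$$
\partial_tU=\mathcal A^k(Y)\nabla_kU,\qquad \partial_tY=\mathcal N(Y,\nabla U).
\tag{4.2}
$$

Let $\hat U=U-\bar U$ and $\hat Y=Y-\bar Y$. With a radius $\rho(t)\le\rho_0$, set

$$
\mathfrak e_\alpha=|\hat U|_{4+\alpha}^2+|\hat Y|_{7/2+\alpha}^2 .
$$

As long as $\mathfrak e_0\le1$, (4.1) gives

$$
|\mathcal A^k(Y)|_{7/2}\le C,\qquad |\mathcal A^k(Y)-\mathcal A^k(\bar Y)|_{15/4}\le C|\hat Y|_{15/4},
$$

$$
|\mathcal N(Y,\nabla U)-\mathcal N(\bar Y,\nabla\bar U)|_{13/4}\le C\big(|\hat U|_{17/4}+|\hat Y|_{13/4}\big).
$$

We use Lemma 4.1 and the inequality $|(g,g')_\alpha|\le|g|_{\alpha-1/4}|g'|_{\alpha+1/4}$. They yield

$$
\tfrac12\mathfrak e_0'\le(\rho'+C_0\rho)\,\mathfrak e_{\kappa/2}+C_0\,\mathfrak e_{1/4}+C_0\varepsilon^2,
\tag{4.3}
$$

with $C_0$ independent of $\rho\le\rho_0$.

Choose $\rho=\rho_0e^{-(C_0+1)t}$. Since $\kappa/2>1/4$, interpolation gives $C_0\mathfrak e_{1/4}\le\rho\,\mathfrak e_{\kappa/2}+C_T\mathfrak e_0$ on $[0,T]$. Hence $\mathfrak e_0\le C_T'\varepsilon^2$ on $[0,T]$ for small $\varepsilon$.

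Sharp Fourier truncations are self-adjoint and commute with the weights. So (4.3) also holds for the Galerkin approximations of the system for $(\hat U,\hat Y)$. A subsequence of these converges to a solution of (4.2) on $[0,T]$ with the same bound.

By (2.3), $\partial_t(U-U(Y))=0$, so $U=U(Y)$. With $\xi=\int_0^tv$ we have $F=I+\nabla\xi$, and we obtain a Gevrey solution of (1.4). For uniqueness, apply the same estimate to the difference of two solutions, starting from a radius smaller than both of theirs. There is then no error term.

For the constraints, note that $S$, $R=\int_0^t\nabla S$ and $\Theta$ are Gevrey, as are the coefficients in (3.2). Apply the preceding estimate to (3.2), with energy $|\Theta|_4^2+|R|_{7/2}^2$ and a smaller initial radius. It shows that $S=R=0$. By Section 3.1, every sheet solves (1.1).

Finally, choose $T_1$ so that $\Phi\Psi\equiv0$ for $t\ge T_1$. By (3.4), $\bar\tau$ has a positive lower bound for these times. The same is then true of $\tau$ on $[T_1,T]$ for small $\varepsilon$. Thus $X(t,\cdot)$ is a diffeomorphism there, and the field is classical. ∎
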